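\documentclass[12pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{claim}{Claim}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}

\title{Propagation of chaos at the critical scale for nonlinear Fokker--Planck equations with general diffusion matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

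\begin{document}
\maketitle

\begin{abstract}
We derive nonlinear Fokker--Planck equations of type
\[
u_t-\sum_{i,j=1}^dD^2_{ij}A_{ij}(u)=0\quad\text{in }(0,\infty)\times\R^d,
\]
and their McKean--Vlasov SDEs, from $N$ diffusing particles whose diffusion matrices depend on the neighbours within distance $\eps$. We work at the critical scale $N\eps^d=1$, where the number of neighbours stays of order one. The interaction is any smooth finite range rule in a fixed ball around the identity matrix. We assume neither reversibility nor monotonicity, and we use no information on invariant measures. In every dimension we construct the effective matrix $A$, prove the hydrodynamic limit, and prove propagation of chaos on path space. The limit is a nonlinear Markov process in the sense of McKean. The key step is a gradient estimate for the particle system which is uniform in the number of particles and holds on the diffusive time scale. It comes from the fact that two neighbouring particles can exchange their roles.
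\end{abstract}

\section{Introduction}

This paper concerns the microscopic origin of nonlinear Fokker--Planck equations (NFPEs) with a full density dependent diffusion matrix,
\begin{equation}\label{fpe}
\frac{\partial u}{\partial t}-\sum_{i,j=1}^dD^2_{ij}A_{ij}(u)=0\quad\text{in }(0,T)\times\R^d,\qquad u(0)=u_0,
\end{equation}
and of the corresponding McKean--Vlasov SDEs
\begin{equation}\label{mv}
dY(t)=\sqrt{2\bar a(u(t,Y(t)))}\,dB(t),\qquad \mathrm{Law}(Y(t))=u(t,x)\,dx,\qquad u(0)=u_0.
\end{equation}
Here $d\ge1$, $\bar a(\rho)=A(\rho)/\rho$ for $\rho>0$, and $\bar a(0)=I$. The microscopic model is
\begin{equation}\label{ps}
dY_k=\Big[2a\Big(\sum_{j=1}^N\delta_{(Y_j-Y_k)/\eps}\Big)\Big]^{1/2}dB_k,\qquad k=1,\dots,N,\qquad \eps=N^{-1/d},
\end{equation}
with independent Brownian motions $B_k$ which are independent of the initial positions. We write $\mu^N_t=\frac1N\sum_k\delta_{Y_k(t)}$.

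Let $v$ be a real or matrix valued function of finite counting measures on $\R^d$. For $X=(X_1,\dots,X_n)\in\R^{dn}$ put $v_k(X)=v(\sum_{j}\delta_{X_j-X_k})$. We call $v$ a \emph{local function} if $v(\xi)$ depends only on the restriction of $\xi$ to the closed unit ball, $v_k\in C_b^\infty(\R^{dn})$ for every $n$, and
\[
[v]:=\sup_{n,X}\ \max\Big\{\max_k|v_k|,\ \max_k\sum_j|\nabla_jv_k|,\ \max_j\sum_k|\nabla_jv_k|\Big\}<\infty .
\]
The two sums measure the total influence received and exerted by one particle. Our hypotheses are the following.

\medskip
\noindent\textbf{Hypothesis (I)}\\
(i) $a$ is a local function with values in the symmetric $d\times d$ matrices.\\
(ii) $[a-I]\le\delta$, where $0<\delta\le\delta_0$. The constant $\delta_0\le\frac12$ depends only on $d$ and is fixed in Sections 3 and 4.

\medskip
\noindent\textbf{Hypothesis (II)}\\
(i) $\mu_0^N\to u_0\,dx$ narrowly in probability, where $u_0\in L^2$ is a probability density.\\
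(ii) $\sup_N\frac1N\E\sum_Qn_Q^2<\infty$, where $Q$ runs over the cubes of the grid $\eps\mathbb Z^d$ and $n_Q=N\mu_0^N(Q)$.

\begin{remark}\label{ex}
Let $K\in C_0^\infty(\R^d)$ be a radial nonincreasing probability density supported in $\{|x|\le\frac12\}$. Let $\Phi$ be smooth and symmetric matrix valued, with $|\Phi(s)|+(1+s)^2|\Phi'(s)|\le\delta'$ on $[0,\infty)$. Then
\begin{equation}\label{example}
a(\xi)=I+\int K(y)\,\Phi\big((K*\xi)(y)\big)\,dy
\end{equation}
satisfies Hypothesis (I) if $\delta'$ is small. For $d\ge2$ and $\Phi(s)=\delta'\frac{s}{1+s}\,e_1\otimes e_1$, even the two-particle system is not reversible. Both facts are proved in the Appendix.
\end{remark}

\begin{remark}\label{iid}
Independent initial positions with density $u_0\in L^2$ satisfy Hypothesis (II), because $\E\sum_Qn_Q^2\le N(1+|u_0|_2^2)$. Deterministic initial positions are also allowed. The scaling $N\eps^d=\kappa\in(0,\infty)$ reduces to \eqref{ps} by a change of units, and it replaces $\bar a(u)$ by $\bar a(\kappa u)$.
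\end{remark}

McKean \cite{McK1,McK2} proposed to attach a nonlinear Markov process to a nonlinear parabolic equation, and to obtain this process as the limit of a particle system. For coefficients which depend pointwise on the density, the first half of this programme is well developed. Barbu and R\"ockner \cite{BR,BRbook} proved existence for general diffusion matrices. Barbu, Li and R\"ockner \cite{BLR} proved uniqueness for diffusion terms $a_{ij}(x)\beta(x,u)$ and constructed the nonlinear Markov process in the sense of \cite{RR}.

The second half has mostly been studied in Oelschl\"ager's moderate regime \cite{Oel}, in which $N\eps^d\to\infty$. Interaction in the diffusion coefficient was treated by Jourdain and M\'el\'eard \cite{JM}, and for systems in \cite{CDHJ}, with $\eps$ decaying logarithmically in $N$. See \cite{BCR} for the related numerical method, and \cite{FP,Wod,Full} for porous medium equations. In the moderate regime a law of large numbers holds within the range of interaction, so the limit coefficient can be read off from the particle system.

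This mechanism is absent when $N\eps^d=1$. The limit coefficient should then be an average in a local equilibrium state, and the problem is one of hydrodynamic limits \cite{Spohn,KL}. The entropy methods of \cite{GPV,Yau}, and Varadhan's theorem on interacting Brownian motions \cite{Var}, use explicit invariant Gibbs measures. Other methods use an order preserving coupling \cite{BGRS}, or the contractivity of lattice spin dynamics with convex potentials \cite{Fritz,FS}. None of these structures is available for \eqref{ps}. Its invariant measures are unknown, and for such anisotropic conservative dynamics they are expected to have long range correlations \cite{GLMS}. Diffusive behaviour without an explicit invariant measure was obtained for a class of coupled maps in \cite{BK}, by renormalization.

Our main result is that both the hydrodynamic limit and propagation of chaos hold for \eqref{ps}, for every interaction satisfying Hypothesis (I). The interaction determines a matrix function $A$ (Theorem \ref{thmA}). Under Hypothesis (II), $\mu^N$ converges to the solution of \eqref{fpe} (Theorem \ref{thmH}), and the empirical measure of the trajectories converges to the law of the unique weak solution of \eqref{mv} (Theorem \ref{thmP}). The strength $\delta$ of the interaction stays fixed as $N\to\infty$. To the best of our knowledge, no hydrodynamic limit was known before for an open set of finite range interacting diffusions. In general $A$ is nonlinear, is not a scalar function times a fixed matrix, and differs from the mean field coefficient (Remark \ref{nontriv}).

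The proof rests on Theorem \ref{thmG}. In Bochner's formula for the particle system, the term without a sign contains only the differences $\nabla_iU-\nabla_jU$ for neighbouring particles $i,j$. If $U$ is symmetric, such a difference changes sign when the two particles are exchanged. The laws of the system started before and after the exchange overlap, uniformly in the number of particles. So the difference must fluctuate by an amount comparable to its own size, and it is therefore controlled by the Hessian term in Bochner's formula.

We use the calculus of Bakry and \'Emery \cite{BE}, applied to independent particles on configuration spaces in \cite{EH}, and the log-Harnack inequality of R\"ockner and Wang \cite{RW}. The permutation symmetry is also central in the homogenization theory of \cite{GGM}, for reversible systems with Poisson invariant measure. The division of the argument into a local replacement step and a macroscopic stability step is classical \cite{GPV,Fritz,FS}.

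We do not treat strong interactions, drifts or $x$-dependent coefficients, and we obtain no rate. Some restriction on the interaction is to be expected, since particles which slow down strongly in crowded regions are predicted to phase separate \cite{CT}.

\medskip
\noindent\textbf{Notation.} We write $|\cdot|$ for the Euclidean norm of vectors, matrices and tensors, $p:q=\sum p_{ij}q_{ij}$, and $|\cdot|_p$ for the norm of $L^p=L^p(\R^d)$. The set of probability densities is $\cP$. For a possibly random field $g$ we put $\|g\|^2=\E\int_0^T|g(t)|_2^2\,dt$, where $T>0$ is arbitrary and fixed. The gradient and Hessian in the variable $X_k$ are $\nabla_k$ and $D_k^2$, and $X^{ij}$ is $X$ with $X_i$ and $X_j$ exchanged. We denote by $\Pi_\rho$ a Poisson process of intensity $\rho$ on $\R^d$, and we set $\langle v\rangle_\rho=\E\,v(\delta_0+\Pi_\rho)$. Constants $C$ depend only on $d$ in Sections 2--4. In Sections 5 and 6 they may also depend on $T$, on the initial data and on test functions, but not on $N$ or on the scales $\ell,r$.

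Section 2 collects preliminary facts. The gradient estimate is proved in Section 3, and $A$ is constructed in Section 4. Section 5 contains the hydrodynamic limit and Section 6 the propagation of chaos.

\section{Preliminaries}

\begin{definition}
A function $u\in L^1_{\rm loc}([0,T)\times\R^d)$ is a \emph{distributional solution} to \eqref{fpe} if
\[
\int_0^T\!\!\int\big(u\,\varphi_t+A(u):D^2\varphi\big)\,dx\,dt+\int u_0\,\varphi(0,\cdot)\,dx=0
\quad\text{for all }\varphi\in C_0^\infty([0,T)\times\R^d).
\]
A \emph{weak solution} to \eqref{mv} is a continuous process on some stochastic basis which has jointly Borel marginal densities $u(t,x)$ and satisfies \eqref{mv}.
\end{definition}

Let $\chi(x)=c_d\,e^{-\sqrt{1+|x|^2}}$ with $\int\chi=1$, and let $\chi_\ell=\ell^{-d}\chi(\cdot/\ell)$. Then
\begin{equation}\label{chi}
|\nabla\log\chi_\ell|\le\ell^{-1},\qquad |D^2\log\chi_\ell|\le C\ell^{-2}.
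\end{equation}
For a matrix field $q$ define
\[
\cT q(t)=\int_0^te^{(t-s)\Delta}\sum_{i,j}D^2_{ij}q_{ij}(s)\,ds .
\]
The Fourier transform in $x$ and Young's inequality in $t$ give
\begin{equation}\label{T}
\|\cT q\|\le\|q\| .
\end{equation}

\begin{proposition}\label{lim}
There is $\lambda_0=\lambda_0(d)\in(0,\frac12]$ with the following property. Let $A(\rho)=\rho I+f(\rho)$, where $f$ is symmetric matrix valued, $\lambda_0$-Lipschitz, and zero for $\rho\le0$. Let $u_0\in\cP\cap L^2$.

\noindent{\rm(a)} Equation \eqref{fpe} has a unique distributional solution $u\in L^2((0,T)\times\R^d)$. It belongs to $C([0,T];L^2)$ and satisfies
\begin{equation}\label{mild}
u=e^{t\Delta}u_0+\cT f(u).
\end{equation}
{\rm(b)} The martingale problem for $\bar a(u(t,x)):D^2$ is well posed, and \eqref{mv} has at most one weak solution in law.
\end{proposition}

\begin{proof}
For $u\in L^2((0,T)\times\R^d)$, equation \eqref{fpe} is equivalent to \eqref{mild}. By \eqref{T}, the right-hand side of \eqref{mild} is a $\frac12$-contraction, so there is a unique solution. Comparing $u$ with its spatial translates gives
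\[
\|u(\cdot+h)-u\|\le2|h|\,\|\nabla e^{t\Delta}u_0\|\le2|h|\,|u_0|_2 .
\]
Hence $u\in L^2(0,T;H^1)$ and $u_t\in L^2(0,T;H^{-1})$, so $u\in C([0,T];L^2)$.

We have $|\bar a-I|\le\lambda_0$, with $\bar a=I$ on $(-\infty,0]$. By \cite[Section 7.1]{SV}, the martingale problem for a Borel diffusion matrix which is uniformly close to $I$, by an amount depending only on $d$, is well posed. This fixes $\lambda_0$.

Let $\tilde u$ be the marginal density of a weak solution to \eqref{mv}. By It\^o's formula it is a distributional solution to \eqref{fpe}. For $s>0$ we have $\|\chi_s*\tilde u\|<\infty$ and $|\chi_s*f(\tilde u)|\le\frac12\chi_s*\tilde u$. The mollified equation and \eqref{T} give $\|\chi_s*\tilde u\|\le2\sqrt T|u_0|_2$. So $\tilde u$ is square integrable and equals $u$. Thus every weak solution solves the same well posed martingale problem.
\end{proof}

In microscopic units, $Y_k(t)=\eps X_k(\eps^{-2}t)$, the system \eqref{ps} becomes
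\begin{equation}\label{micro}
dX_k=\sigma_k(X)\,dW_k,\qquad\sigma_k=(2a_k)^{1/2},\qquad k=1,\dots,n,
\end{equation}
with $n=N$. We consider \eqref{micro} for every $n$. Its coefficients are in $C_b^\infty$, and $I\le\sigma_k^2\le3I$. Let $\cL=\sum_ka_k:D_k^2$ be its generator, $P_t$ its semigroup, and $\E_X$ the expectation when it starts at $X$. The dynamics commutes with permutations and with common translations of the particles.

For symmetric $\sigma,\sigma'\ge I$, the identity $\sigma(\sigma-\sigma')+(\sigma-\sigma')\sigma'=\sigma^2-\sigma'^2$ gives $2|\sigma-\sigma'|\le|\sigma^2-\sigma'^2|$. Together with the Schur test for the matrix $(|\nabla_ja_k|)$, this yields
\begin{equation}\label{lip}
\sum_k|\sigma_k(X)-\sigma_k(Z)|^2\le\delta^2|X-Z|^2\le\tfrac14|X-Z|^2 .
\end{equation}
From now on $\ell\ge1$. We define the local density $m_\ell(X)=\sum_k\chi_\ell(X_k)$. By \eqref{chi}, It\^o's formula and Gronwall's inequality,
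\begin{equation}\label{mass}
\E_X\chi_\ell(X_k(s)-y)\le C\chi_\ell(X_k-y),\qquad0\le s\le\ell^2,\quad y\in\R^d .
\end{equation}

\section{A gradient estimate for the particle system}

\subsection{Exchange of two particles}

The first lemma is the log-Harnack inequality of \cite{RW}. We include the short proof to show that the constant does not depend on $n$.

\begin{lemma}\label{lh}
For every bounded Borel function $g\ge1$ and all $X,Z\in\R^{dn}$,
\[
P_1\log g(Z)\le\log P_1g(X)+|X-Z|^2 .
\]
\end{lemma}

\begin{proof}
By approximation we may take $g\in C_b^\infty$. By \eqref{lip}, two solutions with the same noise satisfy $\E|X(s)-X'(s)|^2\le e^{s/4}|X(0)-X'(0)|^2$. Hence $|\nabla P_s\phi|^2\le2P_s|\nabla\phi|^2$ for $s\le1$ and $\phi\in C_b^2$. The function $\phi_s=\log P_{1-s}g$ satisfies $(\partial_s+\cL)\phi_s\le-\frac12|\nabla\phi_s|^2$. Therefore
\[
\frac d{ds}(P_s\phi_s)(X+s(Z-X))\le-\tfrac12P_s|\nabla\phi_s|^2+|X-Z|\big(2P_s|\nabla\phi_s|^2\big)^{1/2}\le|X-Z|^2 .
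\]
Integrate over $s\in[0,1]$.
\end{proof}

\begin{lemma}\label{swap}
Let $R\ge1$ and $7\sqrt d\,e^{2R^2}\le M\le\infty$. Put
\[
\tau_k=1\wedge\inf\{s:|X_k(s)-X_k(0)|\ge M\}.
\]
Let $G_i,G_j$ be bounded vector valued Borel functions on $[0,1]\times\R^{dn}$ with $G_i(s,Z^{ij})=G_j(s,Z)$ for all $s,Z$. If $|X_i-X_j|\le R$, then
\[
|G_i(0,X)-G_j(0,X)|^2\le16e^{4R^2}\sum_{k\in\{i,j\}}\E_X\big|G_k(\tau_k,X(\tau_k))-G_k(0,X)\big|^2 .
\]
\end{lemma}

\begin{proof}
Let $g=G_i-G_j$, $g_0=g(0,X)$, $E=\{Z:g(1,Z)\cdot g_0\le0\}$ and $p=P_1(X,E)$. Since $g(1,Z^{ij})=-g(1,Z)$ and the dynamics commutes with the exchange, $P_1(X^{ij},E)\ge1-p$.

Suppose $p\le\frac12$. We apply Lemma \ref{lh} to $1+\kappa1_E$ with $Z=X^{ij}$, for which $|X-Z|^2\le2R^2$. This gives
\[
\tfrac12\log(1+\kappa)\le\log(1+\kappa p)+2R^2\quad\text{for all }\kappa>0 .
\]
Hence $p>0$, and the choice $\kappa=1/p$ gives $p\ge\frac14e^{-4R^2}$. This bound is trivial if $p>\frac12$.

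By Doob's inequality, each event $\{\tau_k<1\}$ has probability at most $3d/M^2\le\frac1{16}e^{-4R^2}$. So the event $\{X(1)\in E,\ \tau_i=\tau_j=1\}$ has probability at least $\frac18e^{-4R^2}$. On this event
\[
|g_0|^2\le|g(1,X(1))-g_0|^2\le2\sum_{k\in\{i,j\}}\big|G_k(\tau_k,X(\tau_k))-G_k(0,X)\big|^2 .
\]
Taking expectations proves the lemma.
\end{proof}

\subsection{The weighted estimate}

For a local function $v$ and $t\ge0$ we set
\[
V(X)=\sum_k\chi_\ell(X_k)v_k(X),\qquad U(t,X)=\E_X\int_0^{(\ell^2-t)^+}V(X(s))\,ds,
\]
and
\[
\cE=\sum_i\frac{|\nabla_iU|^2}{\chi_\ell(X_i)},\qquad\cH=\sum_{i,k}\frac{|\nabla_k\nabla_iU|^2}{\chi_\ell(X_i)} .
\]

\begin{theorem}\label{thmG}
If $\delta_0=\delta_0(d)$ is small enough, then for all $n$, $\ell\ge1$, $t\in[0,\ell^2]$ and $X\in\R^{dn}$,
\[
\cE(t,X)+\E_X\int_0^{\ell^2-t}\cH(t+s,X(s))\,ds\le C[v]^2\ell^2m_\ell(X).
\]
\end{theorem}

\begin{proof}
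We may assume that $v$ is real valued and $[v]=1$. The function $U$ is symmetric in the particles and smooth in $X$, with bounded derivatives. It solves $(\partial_t+\cL)U=-V$ for $t<\ell^2$ and vanishes for $t\ge\ell^2$. Put
\[
G_i=\nabla_iU,\qquad H_i^2=\sum_k|\nabla_kG_i|^2,\qquad w_i=\frac1{\chi_\ell(X_i)},\qquad c_{ki}=\frac{|\nabla_ia_k|}{\delta}+|\nabla_iv_k| .
\]
The row and column sums of $(c_{ki})$ are at most $2$. If $c_{ki}\ne0$, then $|X_i-X_k|\le1$, and \eqref{chi} gives $|w_i-w_k|\le2w_k/\ell$. Define
\[
\cJ=\sum_{k,i}w_kc_{ki}|G_i-G_k|^2 .
\]
Differentiating the equation for $U$, we find for $t<\ell^2$
\begin{equation}\label{b}
(\partial_t+\cL)G_i=b_i:=-\sum_k\nabla_ia_k:D_k^2U-\nabla_iV .
\end{equation}
We prove two claims. Their constants do not depend on $\delta\le\frac12$.

\begin{claim}\label{c1}
For every $\eta\in(0,1)$ and $t<\ell^2$,
\[
(\partial_t+\cL)\cE\ge\tfrac12\cH-(C\delta^2+\eta)\cJ-C\ell^{-2}\cE-C\eta^{-1}m_\ell .
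\]
\end{claim}

\begin{proof}
We have $\cE=\sum w_i|G_i|^2$ and $\cH=\sum w_iH_i^2$. By $2a_k\ge I$ and \eqref{chi},
\begin{equation}\label{boch}
(\partial_t+\cL)\cE\ge\cH+2\sum_iw_iG_i\cdot b_i-C\ell^{-1}(\cE\cH)^{1/2}-C\ell^{-2}\cE .
\end{equation}
Let $S_k=\sum_ic_{ki}|G_i-G_k|+\ell^{-1}|G_k|$. Then $\sum_kw_kS_k^2\le C(\cJ+\ell^{-2}\cE)$. Translation invariance gives $\sum_i\nabla_ia_k=0$, and so
\[
\Big|\sum_iw_iG_i\cdot\nabla_ia_k\Big|=\Big|\sum_i(w_iG_i-w_kG_k)\cdot\nabla_ia_k\Big|\le C\delta\,w_kS_k .
\]
In the same way $|\sum_iw_iG_i\cdot\nabla_iv_k|\le Cw_kS_k$. Since $|\nabla\chi_\ell|\le\chi_\ell/\ell$, it follows that $|\sum_iw_iG_i\cdot\nabla_iV|\le C\sum_kS_k$. Using $|D_k^2U|\le H_k$ and $\sum_kw_k^{-1}=m_\ell$, we obtain
\[
\Big|\sum_iw_iG_i\cdot b_i\Big|\le C\big(\delta\cH^{1/2}+m_\ell^{1/2}\big)\big(\cJ+\ell^{-2}\cE\big)^{1/2}.
\]
Insert this in \eqref{boch} and apply Young's inequality.
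\end{proof}

\begin{claim}\label{c2}
There is $C_1=C_1(d)$ such that for $t\le\ell^2$,
\[
\cJ(t,X)\le C_1\E_X\int_0^{1\wedge(\ell^2-t)}(\cH+m_\ell)(t+s,X(s))\,ds .
\]
\end{claim}

\begin{proof}
By symmetry of $U$ we have $G_i(t,Z^{ik})=G_k(t,Z)$. We apply Lemma \ref{swap} to $G_i(t+\cdot,\cdot)$ and $G_k(t+\cdot,\cdot)$, with $R=1$ and $M=7\sqrt d\,e^2$, for every pair $i\neq k$ with $c_{ki}\ne0$. The bounds on the row and column sums give
\[
\cJ(t,X)\le C\sum_iw_i(X)\,\E_X\big|G_i(t+\tau_i,X(\tau_i))-G_i(t,X)\big|^2 .
\]
By It\^o's formula and \eqref{b}, the expectation on the right is at most
\[
6\,\E_X\int_0^{\tau_i\wedge(\ell^2-t)}(|b_i|^2+H_i^2)(t+s,X(s))\,ds .
\]
For $s\le\tau_i$ we have $w_i(X)\le e^Mw_i(X(s))$. Finally, $|\nabla_iV|\le C\chi_\ell(X_i)$, so the Schur test gives $\sum_iw_i|b_i|^2\le C(\cH+m_\ell)$. The claim follows.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{thmG} (continued).} Start the process at $X$ at time $t$, and evaluate all quantities along it. They are integrable, because $U$ has bounded derivatives and the $X_i$ have Gaussian tails. Let $t\le t'\le\ell^2$. By Claim \ref{c2} and the Markov property,
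\[
\E\int_{t'}^{\ell^2}\cJ\,ds\le C_1\,\E\int_{t'}^{\ell^2}(\cH+m_\ell)\,ds .
\]
In Claim \ref{c1} take $\eta=1/(8C_1)$, and let $\delta_0$ be so small that $CC_1\delta_0^2\le\frac18$. Since $\cE=0$ at time $\ell^2$, It\^o's formula and \eqref{mass} give
\[
\E\,\cE(t')+\frac14\E\int_{t'}^{\ell^2}\cH\,ds\le C\ell^{-2}\int_{t'}^{\ell^2}\E\,\cE\,ds+C\ell^2m_\ell(X).
\]
Gronwall's inequality, applied backward on an interval of length at most $\ell^2$, completes the proof.
\end{proof}

The expected space-time average of $v$ at scale $\ell$ is
\[
F^v_\ell(X)=\ell^{-2}U(0,X).
\]
It depends only on the unlabelled configuration, and we set $F^v_\ell(\emptyset)=0$. By \eqref{mass}, $|F_\ell^v|\le C[v]m_\ell$. We denote by $F_\ell^{v,0}$ the same quantity for independent particles, that is, with $I$ in place of $a$ in \eqref{micro}.

\begin{corollary}\label{corG}
For all $X,Z\in\R^{dn}$,
\begin{gather}
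|Z\cdot\nabla F_\ell^v(X)|\le C[v]\,\ell^{-1}m_\ell(X)^{1/2}\Big(\sum_k\chi_\ell(X_k)|Z_k|^2\Big)^{1/2},\label{dir}\\
\E_X\Big|\ell^{-2}\int_0^{\ell^2}V(X(s))\,ds-F_\ell^v(X)\Big|^2\le C[v]^2\ell^{-d}m_\ell(X),\label{var}\\
|F_\ell^v(X)-F_\ell^{v,0}(X)|\le C\delta[v]\,m_\ell(X).\label{free}
\end{gather}
\end{corollary}

\begin{proof}
Estimate \eqref{dir} follows from Theorem \ref{thmG} and the Cauchy--Schwarz inequality.

The difference in \eqref{var} equals $\ell^{-2}\sum_k\int_0^{\ell^2}\nabla_kU\cdot\sigma_k\,dW_k$. We have $\sum_k|\nabla_kU|^2\le C\ell^{-d}\cE$. So \eqref{var} follows from It\^o's isometry, Theorem \ref{thmG} and \eqref{mass}.

For \eqref{free}, let $U^\theta$, $\cH^\theta$ and $\E^\theta$ correspond to the interaction $I+\theta(a-I)$, $\theta\in[0,1]$. This interaction satisfies Hypothesis (I). By Duhamel's formula,
\begin{align*}
|\partial_\theta U^\theta(0,X)|&=\Big|\E_X^\theta\int_0^{\ell^2}\sum_k(a_k-I):D_k^2U^\theta\,ds\Big|\\
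&\le\delta\Big(\E^\theta_X\int_0^{\ell^2}m_\ell\,ds\Big)^{1/2}\Big(\E^\theta_X\int_0^{\ell^2}\cH^\theta\,ds\Big)^{1/2}\le C\delta[v]\ell^2m_\ell(X).
\end{align*}
Integrate in $\theta$.
\end{proof}

\section{The effective diffusion matrix}

\subsection{Dependence on the initial configuration}

Fix any partition of $\R^d$ into the cubes of a grid of mesh $r$, where $1\le r\le\ell$. Let $\rho_r^X(y)$ be $r^{-d}$ times the number of points of $X$ in the cube containing $y$.

\begin{lemma}\label{cmp}
{\rm(a)} If $X'$ is a subconfiguration of $X$, then
\[
|F_\ell^v(X)-F_\ell^v(X')|\le C[v]\,m_\ell(X)^{1/2}m_\ell(X\setminus X')^{1/2}.
\]
{\rm(b)} For any two finite configurations $X,Z$, with $m=m_\ell(X)+m_\ell(Z)$,
\[
|F_\ell^v(X)-F_\ell^v(Z)|\le C[v]\Big(\frac r\ell\,m+m^{1/2}\Big(\int\chi_\ell\,|\rho_r^X-\rho_r^Z|\,dy\Big)^{1/2}\Big).
\]
\end{lemma}

\begin{proof}
(a) Move each point of $X\setminus X'$ radially outward at speed $\ell$, in any direction if it lies at the origin. Call the resulting configuration $X^s$. The weight $\chi_\ell$ of a moving point at time $s$ is at most $e^{1-s}$ times its initial weight, and $m_\ell(X^s)\le m_\ell(X)$. By \eqref{dir},
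\[
\Big|\frac d{ds}F_\ell^v(X^s)\Big|\le C[v]e^{-s/2}m_\ell(X)^{1/2}m_\ell(X\setminus X')^{1/2}.
\]
It remains to show that $F_\ell^v(X^s)\to F_\ell^v(X')$ as $s\to\infty$. Run \eqref{micro} from $X^s$. The particles starting in $X'$ follow their own dynamics until one of the other particles comes within distance $1$ of one of them. The probability that this happens before time $\ell^2$ tends to $0$, because all particles are martingales with bounded diffusion matrices. The contribution of the other particles to $V$ tends to $0$ by \eqref{mass}.

(b) In each cube, delete the surplus points from whichever of $X$ and $Z$ has more points there. Call the results $X'$ and $Z'$. Since $\chi_\ell$ varies by a bounded factor on each cube,
\[
m_\ell(X\setminus X')+m_\ell(Z\setminus Z')\le C\int\chi_\ell|\rho_r^X-\rho_r^Z|\,dy .
\]
Label the points so that $X'_k$ and $Z'_k$ lie in the same cube. Applying \eqref{dir} along the segment from $X'$ to $Z'$ gives $|F_\ell^v(X')-F_\ell^v(Z')|\le C[v]\,m\,r/\ell$. Now use (a) twice.
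\end{proof}

\subsection{Construction of $A$}

Let $B_L$ be the ball of radius $L$ about $0$. By Lemma \ref{cmp}(a), the limit
\[
f_\ell^v(\rho)=\lim_{L\to\infty}\E F_\ell^v(\Pi_\rho\cap B_L),\qquad\rho\ge0,
\]
exists, and for every bounded Borel set $B$,
\begin{equation}\label{trunc}
|\E F_\ell^v(\Pi_\rho\cap B)-f_\ell^v(\rho)|\le C[v]\rho\Big(\int_{B^c}\chi_\ell\Big)^{1/2}.
\end{equation}

\begin{lemma}\label{eff}
For all $\rho,\rho'\ge0$ the following hold.

\noindent{\rm(a)} $f_\ell^v(0)=0$ and $|f_\ell^v(\rho)-f_\ell^v(\rho')|\le C[v]\,|\rho-\rho'|$.

\noindent{\rm(b)} For the constant function $v=1$ we have $f_\ell^1(\rho)=\rho$.

\noindent{\rm(c)} $|f_\ell^v(\rho)-\rho\langle v\rangle_\rho|\le C\delta[v]\rho$.

\noindent{\rm(d)} For every finite configuration $X$, with $m=m_\ell(X)+\rho$,
\[
|F_\ell^v(X)-f_\ell^v(\rho)|\le C[v]\Big(\frac r\ell\,m+m^{1/2}\Big(\int\chi_\ell|\rho_r^X-\rho|\,dy+\rho^{1/2}r^{-d/2}\Big)^{1/2}\Big).
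\]
\end{lemma}

\begin{proof}
(a) For $\rho>0$, the configuration $X=\rho^{-1/d}(\Pi_1\cap B_L)$ is Poisson of intensity $\rho$ in a ball, and $\partial_\rho X_k=-X_k/(d\rho)$. By \eqref{dir},
\[
\E|\partial_\rho F_\ell^v(X)|\le\frac{C[v]}\rho\big(\E m_\ell(X)\big)^{1/2}\Big(\E\sum_k\chi_\ell(X_k)\frac{|X_k|^2}{\ell^2}\Big)^{1/2}\le C[v].
\]
Let $L\to\infty$ and use \eqref{trunc}. At $\rho=0$ use $|f_\ell^v(\rho)|\le C[v]\rho$.

(b) Let $X-y$ be the configuration $X$ shifted by $-y$. By translation invariance, $\int F_\ell^1(X-y)\,dy$ is the number of points of $X$. Hence
\[
\rho|B_L|=\int\E F_\ell^1\big(\Pi_\rho\cap(B_L-y)\big)\,dy .
\]
By \eqref{trunc}, the integral over $y\in B_L$ is $(f_\ell^1(\rho)+o(1))|B_L|$ as $L\to\infty$. For $y\notin B_L$ the integrand is at most $C\rho\int_{B_L-y}\chi_\ell$, which contributes $o(|B_L|)$.

(c) Independent particles started from $\Pi_\rho\cap B_L$ form at time $s$ a Poisson process with intensity $\rho\,e^{s\Delta}1_{B_L}$. This intensity increases to $\rho$ as $L\to\infty$. By the Mecke formula, $\E F_\ell^{v,0}(\Pi_\rho\cap B_L)\to\rho\langle v\rangle_\rho$. Now use \eqref{free}.

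(d) Apply Lemma \ref{cmp}(b) with $Z=\Pi_\rho\cap B$, where $B$ is a finite union of cubes of the grid. On $B$ we have $\E|\rho_r^Z-\rho|\le\rho^{1/2}r^{-d/2}$. Take expectations, use the Cauchy--Schwarz inequality, and let $B$ increase to $\R^d$.
\end{proof}

Write $f_\ell=f_\ell^{a-I}$. These functions are symmetric matrix valued and $C\delta$-Lipschitz. We decrease $\delta_0$ once more, so that their Lipschitz constants are at most the number $\lambda_0$ of Proposition \ref{lim}. The Arzel\`a--Ascoli theorem and Lemma \ref{eff}(a),(c) give the following result.

\begin{theorem}\label{thmA}
Assume Hypothesis (I). There is a sequence $\Lambda$ of scales $\ell\to\infty$ along which $f_\ell$ converges locally uniformly on $[0,\infty)$ to a function $f$. The matrix $A(\rho)=\rho I+f(\rho)$ satisfies $A(0)=0$ and
\[
|A(\rho)-A(\rho')-(\rho-\rho')I|\le C\delta|\rho-\rho'|,\qquad|A(\rho)-\rho\langle a\rangle_\rho|\le C\delta^2\rho .
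\]
\end{theorem}

We fix $\Lambda$ and $A$ once and for all, and we extend $f_\ell$ and $f$ by zero to $\rho<0$. This choice does not involve $N$ or the initial data. The limit theorems below hold along the full sequence $N\to\infty$.

\begin{remark}\label{nontriv}
In \eqref{example} with $\Phi(s)=\delta'\phi(s)\,e_1\otimes e_1$ and $\phi(s)=s/(1+s)$, Theorem \ref{thmA} gives, uniformly in $\rho>0$,
\[
\bar a(\rho)=I+\delta'\Big(\int K(y)\,\E\,\phi\big(K(y)+(K*\Pi_\rho)(0)\big)\,dy\Big)e_1\otimes e_1+O(\delta'^2).
\]
The integral is strictly increasing in $\rho$ and has a positive limit as $\rho\downarrow0$. So for small $\delta'$ the limit equation is nonlinear, and $\bar a$ differs from the mean field coefficient $I+\Phi(\rho)$. If $d\ge2$, then $A$ is not a scalar function times a fixed matrix.
\end{remark}

\section{Convergence to the NFPE}

From now on Hypotheses (I) and (II) hold, and $u$ is the solution given by Proposition \ref{lim}. For a local function $v$ define
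\[
\mu_t^{N,v}=\frac1N\sum_kv_k(X(\eps^{-2}t))\,\delta_{Y_k(t)},\qquad\zeta_\ell^v(t,\cdot)=\chi_{\eps\ell}*\mu_t^{N,v},\qquad\zeta_\ell=\zeta^1_\ell .
\]
Since $N\eps^d=1$, we have $\zeta_\ell^v(t,x)=V(X(\eps^{-2}t)-x/\eps)$ and $\zeta_\ell(t,x)=m_\ell(X(\eps^{-2}t)-x/\eps)$. All fields are extended by zero to $t<0$. With $t_\ell=\eps^2\ell^2$, let
\[
\cM_\ell g(t)=\frac1{t_\ell}\int_{t-t_\ell}^tg(s)\,ds,\qquad z_\ell=\cM_\ell\zeta_\ell,\qquad q_\ell=\cM_\ell\zeta_\ell^{a-I}.
\]

\begin{theorem}\label{thmH}
For every $\varphi\in C_0^\infty((0,T)\times\R^d)$, as $N\to\infty$,
\[
\int_0^T\!\!\int\varphi\,d\mu_t^N\,dt\to\int_0^T\!\!\int\varphi\,u\,dx\,dt,\qquad
\int_0^T\!\!\int\varphi\,d\mu_t^{N,a}\,dt\to\int_0^T\!\!\int\varphi\,A(u)\,dx\,dt
\]
in probability. More precisely, every subsequence has a further subsequence along which
\begin{equation}\label{strong}
\lim_{\Lambda\ni\ell\to\infty}\ \limsup_{N\to\infty}\big(\|z_\ell-u\|+\|q_\ell-f(u)\|\big)=0 .
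\end{equation}
\end{theorem}

\begin{proof}
For $r\in\{1,2,4,\dots\}$ let $\varrho_r(t,x)=\mu_t^N(Q)/|Q|$, where $Q$ is the cube of the grid $\eps r\mathbb Z^d$ which contains $x$. By \eqref{chi},
\begin{equation}\label{equiv}
\varrho_1\le C\zeta_1,\qquad\zeta_\ell\le C\chi_{\eps\ell}*\varrho_1 .
\end{equation}

\begin{claim}\label{c3}
We have
\begin{equation}\label{duh}
\zeta_\ell=e^{t\Delta}\zeta_\ell(0)+\cT\zeta_\ell^{a-I}+\mathcal N_\ell,\qquad\E|\mathcal N_\ell(t)|_2^2\le C\ell^{-d}.
\end{equation}
Moreover, $\E\int_0^t(|\zeta_\ell(s)|_2^2+|\varrho_r(s)|_2^2)\,ds\le Ct$ for $0\le t\le T$.
\end{claim}

\begin{proof}
Apply It\^o's formula to $(e^{(t-s)\Delta}\chi_{\eps\ell})(x-Y_k(s))$ and average over $k$. This gives the identity in \eqref{duh}, where $\mathcal N_\ell$ is an average of $N$ orthogonal stochastic integrals. Hence
\[
\E|\mathcal N_\ell(t)|_2^2\le\frac3N\int_0^\infty|\nabla e^{s\Delta}\chi_{\eps\ell}|_2^2\,ds=\frac3{2N}|\chi_{\eps\ell}|_2^2=C\ell^{-d}.
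\]
Hypothesis (II)(ii) states that $\E|\varrho_1(0)|_2^2\le C$. By \eqref{equiv}, $\E|\zeta_\ell(0)|_2^2\le C$. We also have $|\zeta_\ell^{a-I}|\le\frac12\zeta_\ell$, and $\|\zeta_\ell\|<\infty$ for fixed $N$. So \eqref{T}, used on $[0,t]$, allows us to absorb the middle term of \eqref{duh}. This proves the bound for $\zeta_\ell$. The bound for $\varrho_r$ follows from $|\varrho_r|_2\le|\varrho_1|_2$ and \eqref{equiv}.
\end{proof}

The numbers $\|\varrho_r\|^2$ are bounded and nonincreasing in $r$. Given a subsequence, we pass to a further one along which $\|\varrho_r\|^2\to e(r)$ for every $r$. Put $\omega(r)=(e(r)-\inf e)^{1/2}$, so that $\omega(r)\to0$ as $r\to\infty$.

\begin{claim}\label{c4}
For every $r$ and every $h\in\R^d$,
\[
\limsup_N\|\varrho_r(\cdot,\cdot+\eps h)-\varrho_r\|\le2\omega(r).
\]
\end{claim}

\begin{proof}
Let $R\ge\max(r,|h|)$ be a power of $2$. The grids are nested, so $\|\varrho_r-\varrho_R\|^2=\|\varrho_r\|^2-\|\varrho_R\|^2$. The limit of this quantity is at most $\omega(r)^2$. The shift by $\eps h$ moves at most a fraction $d|h|/R$ of each cube of side $\eps R$ out of that cube. Therefore $\|\varrho_R(\cdot,\cdot+\eps h)-\varrho_R\|^2\le C|h|/R$. Use the triangle inequality, let $N\to\infty$, and then let $R\to\infty$.
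\end{proof}

\begin{claim}\label{c5}
$\displaystyle\lim_{\ell\to\infty}\limsup_N\|q_\ell-f_\ell(z_\ell)\|=0$.
\end{claim}

\begin{proof}
Let $v$ be a local function and $r\le\ell$. Set $F(t,x)=F_\ell^v(X(\eps^{-2}t)-x/\eps)$. For times $t\ge t_\ell$ we use the Markov property at $t-t_\ell$, estimate \eqref{var}, and $\int\zeta_\ell\,dx=1$. For times $t<t_\ell$ we use Claim \ref{c3}. This gives
\[
\|\cM_\ell\zeta_\ell^v-F(\cdot-t_\ell,\cdot)\|^2\le C[v]^2(\ell^{-d}+t_\ell).
\]
Next we apply Lemma \ref{eff}(d) to the configuration $X(\eps^{-2}t)-x/\eps$, with the correspondingly shifted grid and with $\rho=\varrho_r(t,x)$. We get
\[
|F-f_\ell^v(\varrho_r)|\le C[v]\Big(\frac r\ell(\zeta_\ell+\varrho_r)+(\zeta_\ell+\varrho_r)^{1/2}\big(\mathcal D+\varrho_r^{1/2}r^{-d/2}\big)^{1/2}\Big),
\]
where
\[
\mathcal D(t,x)=\int\chi_\ell(h)\,|\varrho_r(t,x+\eps h)-\varrho_r(t,x)|\,dh .
\]
By Minkowski's inequality, Fatou's lemma and Claim \ref{c4}, $\limsup_N\|\mathcal D\|\le2\omega(r)$. Also $\|\varrho_r^{1/2}\|^2=T$ and $\|\zeta_\ell+\varrho_r\|\le C$. The Cauchy--Schwarz inequality now yields
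\[
\limsup_N\big\|\cM_\ell\zeta_\ell^v-f_\ell^v(\varrho_r(\cdot-t_\ell,\cdot))\big\|\le C[v]\Big(\frac r\ell+\omega(r)^{1/2}+r^{-d/4}\Big).
\]
We use this for $v=a-I$ and for $v=1$. Since $f_\ell^1(\rho)=\rho$ and $f_\ell$ is $\frac12$-Lipschitz, $\limsup_N\|q_\ell-f_\ell(z_\ell)\|$ satisfies a bound of the same form. Let $\ell\to\infty$ and then $r\to\infty$.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{thmH} (continued).} The operators $\cM_\ell$ and $\cT$ are convolutions in time, acting on fields which vanish for $t<0$. So they commute, and \eqref{duh} and \eqref{mild} give
\[
z_\ell-u=\big(\cM_\ell e^{t\Delta}\zeta_\ell(0)-e^{t\Delta}u_0\big)+\cT(q_\ell-f(u))+\cM_\ell\mathcal N_\ell .
\]
Fix $\ell$. The quantity $\E|e^{t\Delta}(\zeta_\ell(0)-u_0)|_2^2$ is bounded uniformly in $t$ and $N$. For each $t>0$ it tends to $0$, because $\zeta_\ell(0)\,dx\to u_0\,dx$ narrowly in probability. Since also $t_\ell\to0$, the first term on the right tends to $0$ in $\|\cdot\|$. The last term has norm at most $C\ell^{-d/2}$. For the middle term we use \eqref{T} and
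\[
\|q_\ell-f(u)\|\le\|q_\ell-f_\ell(z_\ell)\|+\tfrac12\|z_\ell-u\|+\|f_\ell(u)-f(u)\| .
\]
The last norm tends to $0$ along $\Lambda$ by dominated convergence. Absorbing $\frac12\|z_\ell-u\|$ and using Claim \ref{c5}, we obtain \eqref{strong}.

Finally, testing $z_\ell$ and $z_\ell I+q_\ell$ against $\varphi$ differs from testing $\mu^N$ and $\mu^{N,a}$ against $\varphi$ by $O(\eps\ell+t_\ell)$. So the two limits in the theorem hold along the subsequence. They do not depend on the subsequence, and hence they hold along the full sequence.
\end{proof}

\section{Propagation of chaos and nonlinear Markov processes}

\begin{theorem}\label{thmP}
Assume Hypotheses (I) and (II), and let $A$ be as in Theorem \ref{thmA}. Then \eqref{mv} has a weak solution, which is unique in law. Let $\mathbf P$ be its law on $C([0,T];\R^d)$. Then
\[
\mathbf Q^N:=\frac1N\sum_{k=1}^N\delta_{Y_k(\cdot)}\longrightarrow\mathbf P\quad\text{narrowly, in probability.}
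\]
If the initial positions are exchangeable, then for each fixed $k$ the law of $(Y_1,\dots,Y_k)$ converges to $\mathbf P^{\otimes k}$.
\end{theorem}

\begin{proof}
The $Y_k-Y_k(0)$ are martingales with bounded diffusion matrices, and the measures $\E\mu_0^N$ are tight. So the mean measures $\E\mathbf Q^N$ are tight, and hence so are the laws of $\mathbf Q^N$. We work along a subsequence for which \eqref{strong} holds and $\mathbf Q^N$ converges in law to a random measure $\mathbf Q$. By Theorem \ref{thmH} and continuity in time, the time marginals of $\mathbf Q$ are almost surely $u(t,x)\,dx$. In particular $u(t)\in\cP$.

We must show that a single particle, and not only the whole population, sees the averaged matrix $\bar a(u)$. Let $g\in C_b^1([0,T]\times\R^d)$ and $\vartheta\in C_0^\infty((0,T)\times\R^d)$ be symmetric matrix fields, with $|g-I|\le1$. Put
\[
\psi_k(t)=\big(a_k(X(\eps^{-2}t))-g(t,Y_k(t))\big):\vartheta(t,Y_k(t)),
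\]
and $\psi_k(t)=0$ for $t\ge T$.

\begin{claim}\label{c6}
\[
\limsup_N\frac1N\sum_k\E\Big(\int_0^T\psi_k\,dt\Big)^2\le4T\sup|\vartheta|\int_0^T\!\!\int|\vartheta|\,|A(u)-gu|\,dx\,dt .
\]
\end{claim}

\begin{proof}
Let $h_k(t,Z)$ be the expectation of $\int_t^\infty\psi_k\,ds$ for the system started from $X(\eps^{-2}t)=Z$. Then $|h_k|\le2T\sup|\vartheta|$ and $h_i(t,Z^{ij})=h_j(t,Z)$. Write $h_k(t)=h_k(t,X(\eps^{-2}t))$. By the Markov property,
\begin{equation}\label{sq}
\frac1N\sum_k\E\Big(\int_0^T\psi_k\,dt\Big)^2=\frac2N\sum_k\E\int_0^T\psi_k(t)h_k(t)\,dt .
\end{equation}
The process $h_k(t)+\int_0^t\psi_k\,ds$ is a bounded martingale. The orthogonality of its increments gives
\begin{equation}\label{time}
\E\int_0^T|h_k(t+s)-h_k(t)|^2\,dt\le Cs,\qquad0\le s\le1 .
\end{equation}

We first show that $h_k$ is nearly constant among nearby particles. Fix $\ell$ and define
\[
\bar h(t,x)=\frac{\sum_j\chi_{\eps\ell}(Y_j(t)-x)\,h_j(t)}{\sum_j\chi_{\eps\ell}(Y_j(t)-x)},\qquad
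\mathcal R(t)=\frac1N\sum_k\int\chi_{\eps\ell}(Y_k(t)-x)\,|h_k(t)-\bar h(t,x)|\,dx .
\]
With $X=X(\eps^{-2}t)$ we have $\mathcal R\le\frac1N\sum_{k,j}p_{kj}|h_k-h_j|$, where
\[
p_{kj}=\int\frac{\chi_\ell(X_k-y)\,\chi_\ell(X_j-y)}{m_\ell(X-y)}\,dy
\]
is a symmetric stochastic matrix. Let $R\ge1$. If $|X_k-X_j|>R$, then every $y$ is at distance more than $R/2$ from one of the two points. So these pairs contribute at most $C\int_{|y|>R/2}\chi_\ell$. To the remaining pairs we apply Lemma \ref{swap}, with $M=\infty$ and $G_k(s,\cdot)=h_k(t+\eps^2s,\cdot)$, and then \eqref{time} with $s=\eps^2$. The result is
\[
\E\int_0^T\mathcal R\,dt\le C\int_{|y|>R/2}\chi_\ell\,dy+Ce^{2R^2}\eps .
\]
Letting $N\to\infty$ and then $R\to\infty$, we see that $\E\int_0^T\mathcal R\,dt\to0$.

For large $N$ the field $\vartheta$ vanishes on $[0,t_\ell]$. Then the right-hand side of \eqref{sq} equals
\[
2\,\E\int_0^T\!\!\int\frac1{t_\ell}\int_0^{t_\ell}\frac1N\sum_k\chi_{\eps\ell}(Y_k(t+s)-x)\,\psi_k(t+s)\,h_k(t+s)\,ds\,dx\,dt .
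\]
We make three replacements in this expression.
\begin{enumerate}
\item We replace $h_k(t+s)$ by $h_k(t)$. By \eqref{time}, the error is $O(t_\ell^{1/2})$.
\item We replace $h_k(t)$ by $\bar h(t,x)$. Conditioning on the past up to time $t$ and using \eqref{mass}, we bound the error by $C\,\E\int_0^T\mathcal R\,dt$.
\item In $\psi_k(t+s)$ we evaluate $g$ and $\vartheta$ at $(t+t_\ell,x)$. The error is $O(\eps\ell+t_\ell)$.
\end{enumerate}
All three errors vanish as $N\to\infty$. What remains is
\[
2\,\E\int_0^{T-t_\ell}\!\!\int\bar h(t,x)\,\big[\vartheta:\big((I-g)z_\ell+q_\ell\big)\big](t+t_\ell,x)\,dx\,dt .
\]
Since $|\bar h|\le2T\sup|\vartheta|$ and $(I-g)u+f(u)=A(u)-gu$, the claim follows from \eqref{strong}.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{thmP} (continued).} Let $\varphi\in C_0^\infty(\R^d)$ and $0\le t_1<t_2\le T$. Approximating $1_{[t_1,t_2]}$ in $L^1(0,T)$ by smooth functions with values in $[0,1]$, we extend Claim \ref{c6} to $\vartheta=1_{[t_1,t_2]}(t)D^2\varphi(x)$. Let $\Gamma$ be a bounded continuous function of the path up to time $t_1$. For a probability measure $Q$ on path space put
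\[
\Xi_g(Q)=\int\Gamma(y)\Big[\varphi(y(t_2))-\varphi(y(t_1))-\int_{t_1}^{t_2}g(t,y(t)):D^2\varphi(y(t))\,dt\Big]Q(dy).
\]
This is a bounded continuous function of $Q$. By It\^o's formula,
\[
\Xi_g(\mathbf Q^N)=\frac1N\sum_k\Gamma(Y_k)\int_0^T\psi_k\,dt+\frac1N\sum_k\Gamma(Y_k)\int_{t_1}^{t_2}\nabla\varphi(Y_k)\cdot\sigma_k\,dB_k .
\]
The terms of the second sum are orthogonal, so it is $O(N^{-1/2})$ in mean square. Claim \ref{c6} therefore gives
\[
\E|\Xi_g(\mathbf Q)|\le C\Big(\int_0^T\!\!\int|\bar a(u)-g|\,u\,dx\,dt\Big)^{1/2},
\]
with $C$ independent of $g$. Let $g$ run through mollifications of $\bar a(u)$, extended by $I$ to $t\notin[0,T]$. These converge boundedly and almost everywhere. The marginals of $\mathbf Q$ are $u(t,x)\,dx$, so we obtain $\Xi_{\bar a(u)}(\mathbf Q)=0$ almost surely.

Using countably many choices of $\varphi,t_1,t_2,\Gamma$, we conclude that $\mathbf Q$ almost surely solves the martingale problem for $\bar a(u):D^2$ with initial law $u_0\,dx$. Its marginal densities are $u$, so it is the law of a weak solution to \eqref{mv}. By Proposition \ref{lim}(b) this law is unique. Thus $\mathbf Q=\mathbf P$ is deterministic and does not depend on the subsequence, which proves the convergence. The last assertion follows from \cite[Chapter I, Proposition 2.2]{Sz}.
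\end{proof}

By Remark \ref{iid}, Theorem \ref{thmP} applies to every initial density in $\cP\cap L^2$. Since $T$ is arbitrary, it gives for every $s\ge0$ and $\nu\in\cP\cap L^2$ a law $\mathbf P_{s,\nu}$ on $C([s,\infty);\R^d)$, that of the solution to \eqref{mv} started from $\nu$ at time $s$.

\begin{corollary}
The limit laws $\mathbf P_{s,\nu}$ form a nonlinear Markov process in the sense of McKean \cite{RR}. That is, the marginal densities $u(t)$ of $\mathbf P_{s,\nu}$ stay in $\cP\cap L^2$, and for $t\ge s$ the conditional law under $\mathbf P_{s,\nu}$ of the path after time $t$, given the past, is the law $\mathbf P_{t,u(t)}$ conditioned on its starting point being the present position.
\end{corollary}

\begin{proof}
By Proposition \ref{lim}(a), $u(t)\in L^2$, and the solution of \eqref{fpe} restarted from $u(t)$ at time $t$ is again $u$. Hence $\mathbf P_{s,\nu}$ and $\mathbf P_{t,u(t)}$ solve the same well posed linear martingale problem after time $t$. Both conditional laws are its solution started from the position at time $t$ \cite[Section 6.2]{SV}.
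\end{proof}

\section*{Appendix}

\noindent\textbf{Proof of the assertions in Remark \ref{ex}.} Here constants may depend on $K$. Put $w(y)=\sum_jK(y-X_j)$, so that
\[
a_k=I+\int K(y-X_k)\,\Phi(w(y))\,dy .
\]
This function is smooth and has range $1$, and $|a_k-I|\le\delta'$. Moreover,
\[
|\nabla_ja_k|\le\delta'\int K(y-X_k)\frac{|\nabla K(y-X_j)|}{(1+w(y))^2}\,dy+\delta'\,|\nabla K|_1\,1_{\{j=k\}} .
\]
Summing over $k$ produces the factor $w/(1+w)^2\le1$. Hence $\sum_k|\nabla_ja_k|\le2\delta'|\nabla K|_1$.

For the sum over $j$, choose $r_0>0$ such that $K$ is bounded below by a positive constant on $B_{3r_0}$. Cover the closed unit ball about $X_k$ by $C$ disjoint cubes $Q$ of diameter $r_0$. Let $w_Q=\sum_{X_j\in Q}K(\cdot-X_j)\le w$. It suffices to show that
\[
\int\frac{\sum_{X_j\in Q}|\nabla K(y-X_j)|}{(1+w_Q(y))^2}\,dy\le C .
\]
Let $s$ be the distance from $y$ to the centre $c_Q$ of $Q$. The integrand vanishes for $s\ge1$. For $s\le2r_0$ the numerator is at most $Cw_Q$. For $s>2r_0$ the angle between $y-X_j$ and $y-c_Q$ is less than $\pi/3$. As $K$ is radial and nonincreasing, the numerator is then at most $-2\partial_sw_Q$. Along each ray from $c_Q$,
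\[
\int_{2r_0}^1\frac{-\partial_sw_Q}{(1+w_Q)^2}\,s^{d-1}ds\le1 .
\]
This proves $[a-I]\le C\delta'$.

Now let $d\ge2$, $n=2$ and $\Phi(s)=\delta'\frac s{1+s}e_1\otimes e_1$. Then $a_1=\mathrm{diag}(\alpha(X_1-X_2),1,\dots,1)$, where $\alpha$ is constant outside the unit ball and $\alpha(0)$ is larger than this constant. A nonzero locally finite reversible measure would have a smooth positive density $h$, by ellipticity, and it would satisfy $\mathrm{div}_{X_1}(a_1h)=0$. So $\alpha h$ would not depend on the first coordinate of $X_1$, and $h$ would not depend on the second. Then $D^2_{12}\log\alpha=0$, which forces $\alpha$ to be constant. This is a contradiction. \hfill$\square$

\end{document}
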